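# Minimum-cost k-edge-connected spanning subgraphs in Õ(m/ε) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a (1+ε)-approximate solution of the cut LP for the minimum-cost k-edge-connected spanning subgraph problem (kECSS) in Õ(m/ε) time. The previous bound was Õ(m/ε²). In the same time we compute an integral (2+ε)-approximation, for every k. Near-linear time at this ratio was previously known only for polylogarithmic k.

## 1. Introduction

Let $G=(V,E)$ be a $k$-edge-connected multigraph with $n\ge2$ vertices, $m$ edges and costs $c\ge0$. The kECSS problem asks for a cheapest $k$-edge-connected spanning subgraph. Fix a root $r\in V$. The standard relaxation is

$$\mathrm{LP}=\min\{c\cdot x:\ x\in[0,1]^E,\quad x(\delta(S))\ge k\ \text{ for all }\emptyset\ne S\subseteq V-r\}.\tag{1}$$

The notation $\tilde O$ hides factors polylogarithmic in $m/\varepsilon$. We count arithmetic operations, including exp, log and floor, at unit cost.

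### Previous results

**The LP.** Chalermsook, Huang, Nanongkai, Saranurak, Sukprasert and Yingchareonthawornchai [1] solve (1) within a factor $1+\varepsilon$ in $\tilde O(m/\varepsilon^2)$ time. This extends the same bound of Chekuri and Quanrud [2] for the Held–Karp relaxation. Koh, Weinstein and Yingchareonthawornchai [3] give a parallel algorithm with $\tilde O(m/\varepsilon^4)$ work.

For explicit packing and covering LPs, dependence $1/\varepsilon$ is known sequentially [4, 5]. Diakonikolas and Kornowski [6] recently achieved it with a width-independent parallel algorithm. However, (1) has exponentially many rows, and it has upper bounds. Replacing the upper bounds by knapsack-cover inequalities can create $m^{\Theta(k)}$ rows for a single cut.

**Integral solutions.** The fastest algorithms we know of with ratio close to 2 are the following.

| Source | Ratio | Time |
|---|---|---|
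| Khuller and Vishkin [7] | $2$ | $\tilde O(kmn)$ |
| Chalermsook et al. [1] | $2+\varepsilon$ | $\tilde O((m+k^2n^{1.5})/\varepsilon^2)$ |
| Zhou [8] | $2$ | $\tilde O(km+k^4n)$ |
| **This paper** | $2+\varepsilon$ | $\tilde O(m/\varepsilon)$ |

### New results

**Theorem 1.** For every $k$ and $\varepsilon\in(0,1)$, a feasible solution of (1) of cost at most $(1+\varepsilon)\mathrm{LP}$ can be computed with high probability in $\tilde O(m/\varepsilon)$ time.

**Theorem 2.** For every $k$ and $\varepsilon\in(0,1)$, a $k$-edge-connected spanning subgraph of cost at most $(2+\varepsilon)\mathrm{LP}$ can be computed with high probability in $\tilde O(m/\varepsilon)$ time.

For example, take $k=\sqrt n$, $m=\Theta(n^{1.5})$ and constant $\varepsilon$. Theorem 2 reduces the time from $\tilde O(n^{2.5})$ to $\tilde O(n^{1.5})$. The Held–Karp bound is twice the value of (1) for $k=1$ (see [2]), so Theorem 1 also improves [2] to $\tilde O(m/\varepsilon)$.

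Theorem 2 rests on a rounding theorem.

**Theorem 3.** Let $\varepsilon,p\in(0,1/2]$, let $k\ge400\ln(n/p)$, and let $x$ be feasible for (1). In time $m\operatorname{polylog}(m/(\varepsilon p))$ one can sample $F\subseteq E$ such that

- $\Pr[e\in F]\le2(1+\varepsilon)x_e$ for every edge $e$, and
- $(V,F)$ is $k$-edge-connected with probability at least $1-p$.

### Methods and credit

Section 2 shows that every near-minimum cut is an interval in one of a few quickly computable vertex orders. Both algorithms use this.

The LP solver uses a smooth, multiscale version of the weight truncation of [1]. It takes implicit proximal steps and computes them by fixed-point iteration, as in Nemirovski's prox-method [9].

The rounding uses the bidirection of [7], followed by random cycle moves in the style of dependent rounding [10]. We show that, with high probability, only near-minimum cuts of the *initial* solution are needed to guide these moves. We track those cuts with a dynamic structure for Monge matrices. Monge structure in cut problems appears in [11], and the tree of row-minimum envelopes follows [12].

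### Results used as black boxes

Besides standard segment trees and dynamic two-dimensional range trees, we use the following.

**(F1)** [13; see also 3] In $\tilde O(m)$ time one can find, with high probability, a minimum cut of a weighted graph. In the same time one can find $O(\log n)$ spanning trees such that, with high probability, every cut of weight at most $4/3$ times the minimum contains at most two edges of one of them.

**(F2)** [14] If the minimum cut has weight $\lambda>0$, then for each integer $\alpha\ge1$ at most $n^{2\alpha}$ cuts have weight at most $\alpha\lambda$.

**(F3)** The 3-edge-connected classes of a multigraph can be found in linear time [15]. Contracting them in a 2-edge-connected multigraph gives a cactus, which is Eulerian.

**(F4)** [16] From an arithmetic straight-line program of size $s$ for a rational function, one obtains a program of size $O(s)$ for all its first partial derivatives.

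**(F5)** [8, Theorem 1.1] A minimum-cost packing of $k$ arc-disjoint $r$-arborescences can be found deterministically in $\tilde O(km+k^4n)$ time. Applied to the bidirected graph, this gives a kECSS solution of cost at most $2\,\mathrm{LP}$ [7, 1].

We use (F5) only in Theorem 2, and only for $k=O(\log(n/\varepsilon))$.

## 2. Near-minimum cuts are intervals

**Lemma 4.** Let $x$ be feasible for (1) and let $p\in(0,1/2]$. In time $m\operatorname{polylog}(m/p)$ one can compute $\operatorname{polylog}(n/p)$ linear orders of $V-r$ with the following property. With probability at least $1-p$, every nonempty $S\subseteq V-r$ with $x(\delta(S))\le4k/3$ is an interval in one of the orders.

*Proof.* Compute the trees of (F1) for the weights $x$, repeating so that the failure probability is at most $p/2$. For each tree $T$, repeat the following $O(\log(n/p))$ times.

1. Sample each edge $e$ independently with probability $1-\exp(-x_e/k)$, and add copies of the sampled edges to $T$.
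2. Double all bridges, obtaining a 2-edge-connected multigraph $H$.
3. Contract the 3-edge-connected classes of $H$, and take an Euler tour starting from the class of $r$.
4. List the classes in order of first visit, list the vertices of each class consecutively, and delete $r$.

Suppose $S\subseteq V-r$ has $|\delta_H(S)|=2$. Then $S$ is a union of classes, and the tour enters it once and leaves it once. So $S$ is an interval.

Now let $x(\delta(S))\le4k/3$, and let $T$ have at most two edges in $\delta(S)$. With probability at least $\exp(-4/3)$, no edge of $\delta(S)$ is sampled. If $T$ has one edge in the cut, that edge is then a bridge, so $|\delta_H(S)|=2$.

Suppose instead that $T$ has two edges $f,f'$ in the cut, with fundamental cuts $D,D'\subseteq E$. Then $\delta(S)=D\triangle D'$, so

$$x(D\cap D')=\tfrac12\big(x(D)+x(D')-x(\delta(S))\big)\ge k/3.$$

Independently of the first event, an edge of $D\cap D'$ is sampled with probability at least $1-\exp(-1/3)$. Its fundamental cycle contains $f$ and $f'$, so neither is doubled. Again $|\delta_H(S)|=2$.

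Thus each repetition succeeds for $S$ with constant probability. By (F2) there are at most $n^4$ sets $S$, and a union bound finishes the proof. ∎

## 3. Covering with upper bounds in Õ(1/ε) iterations

Let $C_1,\dots,C_N\subseteq E$, with repetitions allowed, and let

$$P=\{x\in[0,1]^E:\ x(C_i)\ge k\text{ for all }i\}.$$

A *summation oracle* takes $w\in\mathbb R^E$ and returns $\sum_{i:\,e\in C_i}\exp(-w(C_i))$ for every $e\in E$.

**Proposition 5.** Given $x^0\in P$, one can compute $y\in P$ with

$$c\cdot y\le\min_{x\in P}c\cdot x+\varepsilon\,c\cdot x^0.$$

The algorithm makes $\varepsilon^{-1}\operatorname{polylog}(mN/\varepsilon)$ oracle calls and $m\varepsilon^{-1}\operatorname{polylog}(mN/\varepsilon)$ other operations.

The rest of this section proves the proposition. If $c\cdot x^0=0$, return $x^0$. Otherwise scale so that $c\cdot x^0=1$. It suffices to achieve additive error $O(\varepsilon)$ for $\varepsilon\le1/4$.

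Add $\varepsilon/m$ to every cost. This changes the cost of each point of $P$ by at most $\varepsilon$. Now $c_e\ge\varepsilon/m$ and $c\cdot x^0\le2$. Let $x^*$ be optimal for the new costs, with value $\tau\le2$. Set

$$J=\lceil\log_2k\rceil,\qquad \beta=\frac{\varepsilon}{mN(J+1)},\qquad \zeta_e=\frac{\varepsilon}{m^2c_e}\le\frac1m,$$

$$B=\lceil C_0\ln(2mN/\varepsilon)\rceil,\qquad \eta=B^{-4},$$

where $C_0$ is a sufficiently large absolute constant. For the analysis, put $u=x^*+\zeta$. Then $c\cdot u\le\tau+\varepsilon\le3$.

### 3.1 The potential

The soft minimum $\phi(a,\rho)=-\ln(\exp(-a)+\exp(-\rho))$ is concave, increasing in each argument, and at most $\min\{a,\rho\}$. For $X\in\mathbb R^E_{\ge0}$ and $0\le j\le J$, define

$$h_i(X,\rho)=\sum_{e\in C_i}\phi(X_e,\rho)-k\rho,\qquad H_{ij}(X,\rho)=2^{-j}h_i(X,\rho+j),$$

$$\Phi(X,\rho)=\beta\sum_{i,j}\exp(-H_{ij}(X,\rho)).$$

Scale $j=0$ will enforce feasibility. Each higher scale limits how fast the scale below it can deteriorate as $\rho$ grows. This is what removes the polynomial dependence on $k$.

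The function $\Phi$ is convex. Its negative gradient in $X$ is $g_e=\sum_j\theta_{ej}Q_{ej}$, where

$$\theta_{ej}=\frac1{1+\exp(X_e-\rho-j)},\qquad Q_{ej}=\beta2^{-j}\sum_{i:\,e\in C_i}\exp(-H_{ij}).$$

All $Q_{ej}$ can be computed with $J+1$ oracle calls, using $w_e=2^{-j}\phi(X_e,\rho+j)$.

Define $\hat Q_{ej}$ by replacing $\exp(-H_{ij})$ with $\max\{1,\exp(-H_{ij})\}$, and put $\hat g_e=\sum_j\theta_{ej}\hat Q_{ej}$. The choice of $\beta$ gives

$$g_e\le\hat g_e\le g_e+c_e.\tag{2}$$

Call $(X,\rho)$ *safe* if $H_{ij}(X,\rho)\ge-B$ for all $i,j$.

**Lemma 6.**

(a) If $(X,\rho)$ is safe and $\rho>B$, then $y=\min\{1,X/(\rho-B)\}$ lies in $P$. Hence every safe pair satisfies $c\cdot X\ge\tau(\rho-B)$.

(b) At every point, $\partial_\rho\Phi\le g\cdot u$.

(c) If $(X,\rho)$ is safe, $X'\ge X$ and $0\le s\le1$, then
$$H_{ij}(X',\rho+s)\ge\min\{0,H_{ij}(X,\rho)\}-2sB.$$
From $(X,\rho)$ to $(X',\rho+s)$, each $\hat Q_{ej}$ grows by a factor at most $\exp(2sB)$, and each $\theta_{ej}$ by a factor at most $\exp(s)$.

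*Proof.* (a) Let $F=\{e\in C_i:y_e=1\}$. If $|F|\ge k$, then $y(C_i)\ge k$. Otherwise,

$$-B\le h_i(X,\rho)\le X(C_i\setminus F)-(k-|F|)\rho.$$

Since $k-|F|\ge1$, we get $X(C_i\setminus F)\ge(k-|F|)(\rho-B)$, so again $y(C_i)\ge k$.

(b) The derivative of $2^jH_{ij}$ in the direction $(u,1)$ is

$$\sum_{e\in C_i}(\theta_{ej}u_e+1-\theta_{ej})-k\ge x^*(C_i)-k\ge0,$$

because $x^*_e\le\min\{u_e,1\}$. So the derivative of $\Phi$ in this direction is nonpositive.

(c) Each $H_{ij}$ is nondecreasing in $X$. For $j<J$, concavity of $h_i$ in $\rho$ gives

$$H_{ij}(X,\rho+s)\ge(1-s)H_{ij}(X,\rho)+2sH_{i,j+1}(X,\rho),$$

and safety gives the claim. For $j=J$, use $\partial_\rho H_{iJ}\ge-k/2^J\ge-1$. The growth bounds follow from the definitions. ∎

### 3.2 The iteration

Start with $\rho_0=\ln(2m)$, $X_0=(2\rho_0+J)x^0$ and $z_0=\zeta$.

For $\rho\in[\rho_0,\rho_0+J]$ we have $\phi(0,\rho)\ge-1/(2m)$ and $\phi(2\rho_0+J,\rho)\ge\rho-1/(2m)$. By concavity, $\phi(X_{0,e},\rho)\ge\rho x^0_e-1/(2m)$. So initially $H_{ij}\ge-1/2$, $\Phi\le1$ and $\hat g\le2c$.

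Let $T=\lceil B/\varepsilon\rceil$. For $t=1,\dots,T/\eta$, set $\rho_t=\rho_0+\eta t$ and find positive vectors $\tilde z_t,z_t$ satisfying

$$
\begin{aligned}
&X_t=X_{t-1}+\eta\tilde z_t,\\
&z_{t,e}=\max\Big\{\zeta_e,\ z_{t-1,e}\exp\big(\eta\,(g_e(X_t,\rho_t)/c_e-1)\big)\Big\},\\
&\|\ln\tilde z_t-\ln z_t\|_\infty\le\varepsilon/(4B^3).
\end{aligned}\tag{3}
$$

The step is implicit, since $z_t$ depends on $\tilde z_t$ through $X_t$. Section 3.3 shows how to compute it. Write $\Phi_t,g_t,\hat g_t$ for the values at $(X_t,\rho_t)$.

**Lemma 7.** Suppose steps $1,\dots,t$ satisfy (3). Then $(X_t,\rho_t)$ is safe, and

$$\zeta\le z_t\le\exp(B)\zeta,\qquad \hat g_t\le B^3c,\qquad (1-\varepsilon)\,c\cdot X_t\le\tau\eta t+3B.$$

*Proof.* The claims hold for $t=0$. Assume them for all earlier times. By Lemma 6(c), $\hat g$ grows by a factor at most $\exp(3\eta B)\le2$ in each step up to $t$. In particular, $g_t\le2B^3c$.

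*An energy inequality.* Define

$$D(z)=\sum_ec_e\big(u_e\ln(u_e/z_e)-u_e+z_e\big)\ge0.$$

Using $z'-z\le z'\ln(z'/z)$, we have

$$D(z_t)-D(z_{t-1})\le\sum_ec_e(z_{t,e}-u_e)\ln\frac{z_{t,e}}{z_{t-1,e}}\le\eta\,(g_t-c)\cdot(z_t-u).$$

The second inequality holds term by term. It is an equality unless the floor $\zeta_e$ is active. In that case the logarithm is at least $\eta(g_{t,e}/c_e-1)$, and $z_{t,e}-u_e\le0$.

Convexity and Lemma 6(b) give $\Phi_t-\Phi_{t-1}\le\eta\,g_t\cdot(u-\tilde z_t)$. So in step $t$ the quantity $\Phi+D$ increases by at most

$$\eta\big[c\cdot u-c\cdot\tilde z_t+(g_t-c)\cdot(z_t-\tilde z_t)\big]\le\eta\big[\tau+\varepsilon-(1-\varepsilon)\,c\cdot\tilde z_t\big].$$

Here we used $|g_t-c|\le2B^3c$ and the last line of (3). The same bound holds for earlier steps.

We have $D(\zeta)\le3\ln(3m^2/\varepsilon)$, so $\Phi_0+D(\zeta)+c\cdot X_0\le B$. Also $\varepsilon\eta t\le2B$. Summing over the steps gives

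$$\Phi_t+D(z_t)+(1-\varepsilon)\,c\cdot X_t\le\tau\eta t+3B.\tag{4}$$

This proves the cost bound.

*Safety and the bound on $z_t$.* Lemma 6(a) at time $t-1$ gives $c\cdot X_t\ge c\cdot X_{t-1}\ge\tau(\eta t-B)$. Substituting into (4) gives $\Phi_t+D(z_t)\le9B$.

Thus $\exp(-H_{ij})\le9B/\beta\le\exp(B)$, which is safety. Moreover $D(z)\ge c\cdot z/2-c\cdot u$, so $c\cdot z_t\le24B$. Hence $z_{t,e}/\zeta_e\le24Bm^2/\varepsilon\le\exp(B)$.

*The gradient bound.* Suppose $\hat g_{t,e}>B^3c_e$. Over $B^3$ steps, $\hat g_e$ grows by a factor at most $\exp(3)<21$. Since $\hat g_{0,e}\le2c_e$, we must have $t>B^3$, and $\hat g_e>B^3c_e/21$ throughout the last $B^3$ steps.

By (2) and (3), these steps increase $\ln z_e$ by at least $(B^3/21-2)/B>B$. This contradicts $\zeta\le z\le\exp(B)\zeta$. ∎

After the last step, return the point $y$ of Lemma 6(a). It lies in $P$, and

$$c\cdot y\le\frac{\tau T+3B}{(1-\varepsilon)(T-B)}=\tau+O(\varepsilon).$$

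There are $O(B^5/\varepsilon)$ steps. It remains to implement one.

### 3.3 Computing a step

Suppose steps $1,\dots,t-1$ have been performed, so Lemma 7 applies to them. Let

$$\mathcal B=\{v\in\mathbb R^E:\|v-\ln z_{t-1}\|_\infty\le1\},\qquad X(v)=X_{t-1}+\eta\exp(v).$$

Write $H_{ij}(v)$, $Q_{ej}(v)$, $\hat Q_{ej}(v)$ and $\theta_{ej}(v_e)$ for the values at $(X(v),\rho_t)$. Note that $\theta_{ej}$ depends only on $v_e$.

**Lemma 8.** For $v\in\mathcal B$, we have $\|\nabla_vQ_{ej}(v)\|_1=O(\eta B^4)\,\hat Q_{ej}(v)$.

*Proof.* Fix $i,j$, and put

$$H=H_{ij}(v),\qquad W=2^{-j}\sum_{e\in C_i}\theta_{ej}(v_e)\exp(v_e).$$

Then $\|\nabla_vH\|_1=\eta W$. It suffices to show that $W\exp(-H)=O(B^4)\max\{1,\exp(-H)\}$.

Each completed step increases $\ln z_e$ by at most $\eta B^3=1/B$. If $t\le B$, then $\exp(v)\le8\zeta$, so $W\le8$ and we are done.

If $t>B$, then $\tilde z_s\ge\exp(v)/21$ for $t-B<s<t$. Hence $X(v)-X_{t-B}\ge\exp(v)/(21B^3)$. Since $H_{ij}$ is concave and nondecreasing in $X$,

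$$H-H_{ij}(X_{t-B},\rho_t)\ \ge\ \nabla_XH_{ij}(X(v),\rho_t)\cdot\big(X(v)-X_{t-B}\big)\ \ge\ \frac{W}{21B^3}.$$

Lemma 6(c) gives $H_{ij}(X_{t-B},\rho_t)\ge-3B$. Therefore $W\le21B^3(H+3B)$. The claim follows because $H\exp(-H)\le1$. ∎

For $v,v'\in\mathcal B$, define

$$R_e(v,v')=\max\Big\{\ln\zeta_e,\ \ln z_{t-1,e}+\eta\Big(\frac1{c_e}\sum_j\theta_{ej}(v'_e)Q_{ej}(v)-1\Big)\Big\}.$$

By Lemmas 6(c) and 7, $\sum_j\theta_{ej}(v'_e)\hat Q_{ej}(v)\le2B^3c_e$. This has three consequences, in the $\ell_\infty$ norm.

- $R$ maps $\mathcal B\times\mathcal B$ into $\mathcal B$, because $2\eta B^3\le1$.
- By Lemma 8, $R$ is Lipschitz in $v$ with constant $O(\eta^2B^7)=O(1/B)\le1/2$.
- As a function of $v'$, $R_e$ depends only on $v'_e$ and is nonincreasing. It is $\exp(B)$-Lipschitz, because $|\theta'_{ej}(v'_e)|\le\eta\exp(v'_e)\theta_{ej}(v'_e)$ and $\exp(v'_e)\le\exp(B+1)$.

So the equation $v'=R(v,v')$ has a unique solution $v'=\Psi(v)\in\mathcal B$. The map $\Psi$ is a $1/2$-contraction. Indeed, if $\Psi_e(v)\ge\Psi_e(w)$, monotonicity gives

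$$\Psi_e(v)-\Psi_e(w)\le R_e(v,\Psi(w))-R_e(w,\Psi(w))\le\tfrac12\|v-w\|_\infty.$$

We can evaluate $\Psi$ to accuracy $\exp(-3B)$ with $J+1$ oracle calls and $O(B)$ bisection steps per coordinate. After $O(B)$ iterations we obtain $v\in\mathcal B$ within $3\exp(-3B)$ of the fixed point. Then

$$\|R(v,v)-v\|_\infty\le3(\exp(B)+2)\exp(-3B)\le\varepsilon/(4B^3).$$

So $\tilde z_t=\exp(v)$ and $z_t=\exp(R(v,v))$ satisfy (3). This proves Proposition 5. ∎

## 4. Proof of Theorem 1

**Lemma 9.** Fix an order of $V-r$. The cuts $\delta(I)$ of all intervals $I$ have a summation oracle that runs in $O(m\log n)$ time.

*Proof.* Give $r$ position 0 and put $a_e=\exp(-w_e)$. Let

$$Z=\sum_{1\le i\le j<n}\ \prod_{e\in\delta([i,j])}a_e.$$

The required outputs are $a_e\,\partial Z/\partial a_e$.

An edge with endpoint positions $\ell<h$ crosses $[i,j]$ exactly when $i\le\ell\le j<h$ or $\ell<i\le h\le j$. These are two disjoint rectangles in the $(i,j)$-plane.

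Sweep over $j$, keeping a segment tree over $i$ that supports range multiplication and range sums. All entries start at 1. Multiply by $a_e$ when a rectangle of $e$ opens, and by $1/a_e$ when it closes. For each $j$, add the sum over $i\le j$ to $Z$. This is a straight-line program of size $O(m\log n)$, and (F4) applies. ∎

To start, use binary search and (F1) to find the least edge cost $c^*$ such that the edges of cost at most $c^*$ form a $k$-edge-connected spanning subgraph. Let $x$ be their indicator vector. Some cut has at most $k-1$ edges cheaper than $c^*$, so $\mathrm{LP}\ge c^*$. Thus $c\cdot x\le m\,\mathrm{LP}$.

Now repeat the following round.

1. Apply Lemma 4 to $x$, with $p=1/\operatorname{poly}(m/\varepsilon)$.
2. Let $C_1,\dots,C_N$ be the cuts of all intervals in all the orders, so $N=\tilde O(n^2)$. Apply Proposition 5 with $x^0=x$ and accuracy $\varepsilon/4$, obtaining $y$.
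3. Replace $x$ by $x'=\frac34x+\frac14y$.

The vector $x'$ is feasible for (1). If $x(\delta(S))\le4k/3$, then both $x$ and $y$ satisfy the constraint for $S$. Otherwise $\frac34x$ already satisfies it.

The polytope $P$ contains the feasible region of (1), so

$$c\cdot x'\le\Big(\frac34+\frac\varepsilon{16}\Big)c\cdot x+\frac14\mathrm{LP}.$$

This recurrence contracts by a factor at most $13/16$ toward $\mathrm{LP}/(1-\varepsilon/4)$. After $O(\log(m/\varepsilon))$ rounds, $c\cdot x\le(1+\varepsilon)\mathrm{LP}$. By Lemma 9, each round takes $\tilde O(m/\varepsilon)$ time. ∎

## 5. Proof of Theorem 3

### 5.1 Setup

Let $L=\lceil\log_2(m/\varepsilon)\rceil$ and

$$\bar x_e=2^{-L}\big\lfloor2^L\min\{1,(1+\varepsilon)x_e\}\big\rfloor\le(1+\varepsilon)x_e.$$

The vector $\bar x$ is feasible. To see this, suppose a cut has $f<k$ edges with $(1+\varepsilon)x_e\ge1$. Its other edges have $x$-weight at least $k-f\ge1$. So its $\bar x$-weight is at least $f+(1+\varepsilon)(k-f)-\varepsilon\ge k$.

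Apply Lemma 4 to $\bar x$ with failure probability $p/2$, and let $\mathcal I$ be the family of all intervals of the resulting orders.

Replace each edge $e$ by two opposite arcs of weight $\bar x_e$. At each vertex $v$, add a loop with weight in $[0,1)$ so that the total weight $d(v)$ of arcs with head $v$ is an integer. Let $z$ denote the arc weights. They will change, but $d$ will not.

Write $A[S]$ for the arcs with both ends in $S$. For nonempty $S\subseteq V-r$, the weight entering $S$ is

$$\operatorname{in}(S)=d(S)-z(A[S]).\tag{5}$$

Call $z$ *feasible* if $\operatorname{in}(S)\ge k$ for all such $S$, and call $S$ *tight* if equality holds. Initially $\operatorname{in}(S)=\bar x(\delta(S))$, so $z$ is feasible.

We run phases $\gamma=2^{-L},2^{-L+1},\dots,1/2$. In phase $\gamma$ all weights are multiples of $\gamma$. An arc is *odd* if its weight is an odd multiple of $\gamma$. The phase ends when no odd arc remains.

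After the last phase $z$ is integral. We output the set $F$ of edges that have an arc of weight 1. If $z$ is still feasible, then $(V,F)$ is $k$-edge-connected.

### 5.2 Classes and moves

Let $z$ be feasible. A vertex set $S$ *separates* two arcs if exactly one of them lies in $A[S]$. Two arcs of positive weight are *equivalent* if no tight set separates them. We call the equivalence classes simply *classes*.

Two vertex sets *cross* if they intersect and neither contains the other. Let $\mathcal L$ be a maximal laminar family of tight sets. It is used only in the analysis. We need the standard uncrossing fact:

> (U) If $S$ crosses $T\in\mathcal L$, then each of $S\cap T$ and $S\cup T$ crosses fewer members of $\mathcal L$ than $S$ does.

Indeed, by laminarity any member crossing one of these two sets also crosses $S$, while $T$ crosses neither.

**Lemma 10.**

(a) Two positive arcs are equivalent if and only if no member of $\mathcal L$ separates them.

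(b) Every class contains an even number of odd arcs.

(c) If $Y$ crosses no member of $\mathcal L$, then $Y$ separates arcs within at most one class.

*Proof.* For crossing sets $S,T$,

$$\operatorname{in}(S)+\operatorname{in}(T)=\operatorname{in}(S\cap T)+\operatorname{in}(S\cup T)+z(\text{arcs between }S\setminus T\text{ and }T\setminus S).\tag{6}$$

If $S$ and $T$ are tight, then so are $S\cap T$ and $S\cup T$, and the last term vanishes. On positive arcs we therefore have

$$\mathbf 1_{A[S]}+\mathbf 1_{A[T]}=\mathbf 1_{A[S\cap T]}+\mathbf 1_{A[S\cup T]}.$$

A tight set crossing no member of $\mathcal L$ belongs to $\mathcal L$. By (U) and induction, for every tight $S$ the vector $\mathbf 1_{A[S]}$, restricted to positive arcs, is a linear combination of the vectors $\mathbf 1_{A[T]}$ with $T\in\mathcal L$. This proves (a).

For $T\in\mathcal L\cup\{V\}$, let $K_T$ consist of the positive arcs of $A[T]$ that lie in no $A[T']$ with $T'$ a child of $T$. By (a), the classes are the nonempty sets $K_T$. Each $z(A[T])$ is an integer, by (5) or by $z(A[V])=d(V)$. So $z(K_T)$ is an integer, hence an even multiple of $\gamma$. This proves (b).

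For (c), let $T$ be the smallest member of $\mathcal L\cup\{V\}$ containing $Y$. Every class other than $K_T$ is contained in $A[Y]$ or disjoint from it. ∎

A *move* uses $2q$ distinct odd arcs, arranged in pairs $(a_1,b_1),\dots,(a_q,b_q)$, such that

- $a_i$ and $b_i$ are equivalent,
- different pairs lie in different classes, and
- $b_i$ and $a_{i+1}$ have the same head, with indices taken cyclically.

The move draws a uniform sign $\sigma\in\{\pm1\}$, adds $\sigma\gamma$ to every $z_{a_i}$, and subtracts $\sigma\gamma$ from every $z_{b_i}$. It preserves $d$ and keeps all weights in $[0,1]$. None of its arcs is odd afterwards.

**Lemma 11.** A move has the following properties.

(a) If $Y$ crosses no member of $\mathcal L$, then $\operatorname{in}(Y)$ changes by $0$ or $\pm\gamma$.

(b) Tight sets remain tight, and $z$ remains feasible.

(c) The arcs of a class not used by the move remain equivalent.

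*Proof.* By Lemma 10(c), $Y$ separates at most one of the pairs. With (5), this proves (a).

A tight set separates no pair, so it remains tight. A set that is not tight has slack at least $\gamma$. So by (a), no set that crosses no member of $\mathcal L$ becomes violated.

Suppose some set is violated after the move, and choose such a set $S$ crossing the fewest members of $\mathcal L$. It crosses some $T\in\mathcal L$, which is still tight. By (6), $S\cap T$ or $S\cup T$ is violated, and by (U) this contradicts the choice of $S$. This proves (b).

For (c), extend $\mathcal L$ to a maximal laminar family of tight sets for the new weights. By maximality of $\mathcal L$, a new member $Y$ was not tight before. So $Y$ separates a pair of the move, and by Lemma 10(c) it splits no other class. Now apply Lemma 10(a) to the new family. ∎

From now on, $\mathcal L$ is extended in this way after each move, by a fixed rule. In particular, it only grows.

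### 5.3 Finding tight intervals

The operation $\mathrm{Separate}(a,b)$ returns a tight member of $\mathcal I$ that separates $a$ and $b$, or reports that none exists. By Lemma 10(a), it decides equivalence correctly as long as $\mathcal L\subseteq\mathcal I$.

A matrix $M$ is *Monge* if $M(i,j)+M(i',j')\le M(i,j')+M(i',j)$ whenever $i<i'$ and $j<j'$.

**Lemma 12.** Let $M$ be an integer matrix with at most $s$ rows and $s$ columns, given by access to its current entries. An update adds $1$ or $-1$ to a contiguous rectangle, and $M$ is Monge before and after every update. Then a minimum entry can be maintained with $s\operatorname{polylog}s$ operations and entry evaluations initially, and $\operatorname{polylog}s$ per update.

*Proof.* Within any range of columns, the position of the leftmost row minimum is nondecreasing in the row index.

Build a balanced binary tree over the columns. At each internal node store a *threshold*: the first row whose leftmost minimum, within that node's range, lies in the right child. The leftmost minimum of any row within any node is then found by one descent. A node's threshold can be computed from the thresholds below it by binary search over the rows.

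Adding a constant to a rectangle $R\times C$ preserves the threshold at every node whose range is contained in $C$ or disjoint from $C$. We recompute the other $O(\log s)$ thresholds bottom-up.

We also keep the row-minimum values in a segment tree supporting range addition and global minimum. To add $\sigma=\pm1$ on $R\times C$, first add $\sigma/2$ and repair the thresholds. The intermediate matrix is an average of two Monge matrices, so it is Monge.

Fix a row in $R$, and let $\alpha$ and $\alpha'$ be its old minima inside and outside $C$ (with $\alpha'=\infty$ if $C$ contains all columns). By integrality, the full update changes the row minimum exactly when $\alpha+\sigma/2<\alpha'$, and the change is then $\sigma$. This condition says that the row's leftmost minimum in the intermediate matrix lies in $C$.

By monotonicity, these rows form an interval, which we find by binary search. Add $\sigma$ to their stored minima, and then apply the second half of the update. ∎

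**Lemma 13.** In each phase, after near-linear preprocessing, a change of one arc weight by $\pm\gamma$ takes polylogarithmic amortized time. So does a call to Separate, provided $z$ is feasible.

*Proof.* Treat each order separately. Store the arcs as weighted points (tail position, head position) in a range tree. This evaluates $\operatorname{in}(I)$ for any interval $I$ in polylogarithmic time.

Build a balanced binary search tree on the positions. A node with pivot $s$ is responsible for the intervals $[s-i,s+j]$, $i,j\ge0$, that lie within its range. Every interval belongs to one node. The node's matrix

$$M(i,j)=\operatorname{in}([s-i,s+j])/\gamma$$

is integral. It is Monge by (6), for any nonnegative weights. Maintain it with Lemma 12. The matrices have $O(n\log n)$ rows and columns in total.

The entries whose interval contains a given vertex form a suffix of the rows, a suffix of the columns, everything, or nothing. So the intervals entered by a given arc form a rectangle. This rectangle is empty except at the $O(\log n)$ nodes whose range contains the arc's head. This handles weight changes.

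For Separate, it suffices by symmetry to find a tight interval that contains both ends of $a$ and omits a specified end of $b$. Visit the $O(\log n)$ nodes whose range contains the head of $a$. For each of the three membership conditions, temporarily add 1 to the entries that violate it. These additions affect whole rows or whole columns, so they preserve the Monge property.

All original entries are at least $k/\gamma$. Hence the node has a suitable interval exactly when its new minimum is $k/\gamma$. Read off the answer and undo the additions. ∎

### 5.4 Executing a phase

Assume for now that $\mathcal L\subseteq\mathcal I$ whenever Separate is called.

We maintain a partition of the odd arcs into *blocks*, such that equivalent odd arcs are in the same block. At the start of a phase there is one block. We also maintain a path

$$v_0,(a_1,b_1),v_1,\dots,(a_q,b_q),v_q.$$

Its vertices are distinct, $a_i$ has head $v_{i-1}$, and $b_i$ has head $v_i$. Each pair consists of equivalent odd arcs, and different pairs lie in different blocks. Initially $q=0$.

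While an odd arc exists, do the following.

1. If $q=0$, choose any odd arc $a$ and let $v_0$ be its head. Otherwise choose an odd arc $a\ne b_q$ with head $v_q$. One exists because $d(v_q)$ is an integer, and it is not on the path.
2. If the block of $a$ contains a path pair $(a_i,b_i)$, put $b=b_i$. Otherwise let $b$ be any other arc of that block. One exists by Lemma 10(b).
3. Call $\mathrm{Separate}(a,b)$. If it returns $S$, split this block into its arcs inside and outside $A[S]$, and return to step 1.
4. If the head of $b$ is not on the path, append $(a,b)$ and that head to the path.
5. Otherwise the head of $b$ is some $v_i$. Perform the move on $(a_{i+1},b_{i+1}),\dots,(a_q,b_q),(a,b)$, and delete its arcs from their blocks. Cut the path back to $v_{i-1}$ if $b=b_i$, and to $v_i$ otherwise.

*Correctness.* Blocks are split only by tight sets, and tight sets remain tight. So equivalent odd arcs always share a block. In particular, a split never divides a path pair.

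The pairs used in step 5 lie in different blocks, hence in different classes, so they form a valid move. The pairs that stay on the path lie in other blocks. They remain equivalent by Lemma 11(c).

*Running time.* Each arc takes part in at most one move per phase. Every pair that leaves the path loses an arc to a move. Every split produces two nonempty blocks. So a phase has $O(m)$ iterations and $O(m)$ weight changes.

For each block and each order, store the block's arcs in a dynamic range tree indexed by endpoint positions. For an interval $S$, the set $A[S]$ is a square in these coordinates. To split a block, count both parts, report the smaller one, and transfer it to a new block. Each arc is transferred $O(\log m)$ times.

With Lemma 13, all $L$ phases take $m\operatorname{polylog}(m/(\varepsilon p))$ time. If the algorithm ever gets stuck or exceeds this time bound, it aborts and outputs $F=\emptyset$.

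### 5.5 The intervals suffice

Condition on the success of Lemma 4. Initially every tight set has $\bar x(\delta(S))=k$, so $\mathcal L\subseteq\mathcal I$.

**Lemma 14.** With probability at least $1-p/2$, the inclusion $\mathcal L\subseteq\mathcal I$ holds throughout all phases.

*Proof.* Let $t^*$ be the first move after which the inclusion fails, if there is one. All moves up to and including $t^*$ are valid.

Fix $Y\notin\mathcal I$, so that $\mu:=\bar x(\delta(Y))>4k/3$. Follow $\operatorname{in}(Y)$, which starts at $\mu$. Stop when the algorithm ends, or as soon as one of the following holds:

- move $t^*$ has been made;
- $Y$ crosses a member of $\mathcal L$;
- $|\operatorname{in}(Y)-\mu|\ge\mu/4$.

Each increment has the form $\sigma_t\Delta_t$, where $\Delta_t$ is determined before the sign $\sigma_t$ is drawn. By Lemma 11(a), $|\Delta_t|\in\{0,\gamma\}$ in phase $\gamma$.

A nonzero increment uses up an odd arc entering $Y$. If the process has not stopped when phase $\gamma$ begins, there are at most $5\mu/(4\gamma)$ such arcs, since each has weight at least $\gamma$. So on every execution,

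$$\sum_t\Delta_t^2\le\sum_\gamma\gamma^2\cdot\frac{5\mu}{4\gamma}\le\frac{5\mu}4.$$

For every real $\lambda$, the process $\exp\big(\lambda\sum_t\sigma_t\Delta_t-\frac{\lambda^2}2\sum_t\Delta_t^2\big)$ is a supermartingale. Taking $\lambda=\pm1/5$ shows that the stopped process ends at distance at least $\mu/4$ from $\mu$ with probability at most $2\exp(-\mu/40)$.

Suppose $Y$ joins $\mathcal L$ at move $t^*$. Since $\mathcal L$ only grows, $Y$ never crossed one of its members. Also $\operatorname{in}(Y)=k<3\mu/4$ at that time. So the stopped process does end at distance at least $\mu/4$.

Group the sets $Y$ according to $\alpha k<\mu\le(\alpha+1)k$, for integers $\alpha\ge1$. By (F2) and $k\ge400\ln(n/p)$, the probability that $t^*$ exists is at most

$$\sum_{\alpha\ge1}2n^{2\alpha+2}\exp(-\alpha k/40)\le2\sum_{\alpha\ge1}p^{10\alpha}\le p/2.\qquad∎$$

Thus, with probability at least $1-p$, the algorithm ends with a feasible integral $z$, and $(V,F)$ is $k$-edge-connected.

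Finally, every change to an arc weight has a fresh uniform sign. So each arc weight, frozen if the algorithm aborts, is a martingale in $[0,1]$. For an edge $e$ with arcs $a,a'$, the final weights therefore satisfy

$$\Pr[e\in F]\le\mathbb E[z_a+z_{a'}]=2\bar x_e\le2(1+\varepsilon)x_e.$$

This proves Theorem 3. ∎

## 6. Proof of Theorem 2

Put $\varepsilon'=\varepsilon/10$ and $p=\varepsilon'/4$.

If $k<400\ln(n/p)$, then (F5) gives a solution of cost at most $2\,\mathrm{LP}$ in $\tilde O(m)$ time.

Otherwise, use Theorem 1 to compute a feasible $x$ with $c\cdot x\le(1+\varepsilon')\mathrm{LP}$. Apply Theorem 3 with parameters $\varepsilon'$ and $p$. The output has expected cost at most $2(1+\varepsilon')^2\mathrm{LP}$. By Markov's inequality, with probability at least $\varepsilon'/2$ its cost is at most

$$2(1+\varepsilon')^3\,\mathrm{LP}\le(2+\varepsilon)\mathrm{LP}.$$

So with probability at least $\varepsilon'/4$, the output is both this cheap and $k$-edge-connected.

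Repeat the rounding $O(\varepsilon^{-1}\log n)$ times, test each output with (F1), and return the cheapest one that is $k$-edge-connected. Each repetition takes $\tilde O(m)$ time, so the total time is $\tilde O(m/\varepsilon)$. ∎
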